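\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Hm}{\mathcal H^1}
\newcommand{\N}{\mathcal N}
\newcommand{\Sr}{\mathcal S}
\newcommand{\dd}{\operatorname{div}\operatorname{div}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{cor*}{Corollary}

\begin{document}

\title{Blister networks as the $\Gamma$-limit of a compressed film that debonds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A compressed film bonded to a substrate can shed its excess length by lifting off along narrow blisters. We study the von K\'arm\'an model with debonding of Bourne, Conti, and M\"uller [J. Nonlinear Sci. 27 (2017)], whose parameters are the thickness $\sigma$ and the bonding strength $\gamma$. For $\sigma^{1/2}\ll\gamma\ll\sigma^{-1}$ their upper and lower bounds on the minimum energy differ by a power. We identify the $\Gamma$-limit throughout this range, for a film clamped along the boundary of a convex domain. In the limit all the compression is absorbed on a rectifiable network of curves, and absorbing a length $\theta$ costs $3\pi^{2/3}(\sigma\gamma)^{2/3}\theta^{1/3}$ per unit length of curve. This gives the minimum energy and the debonded area with their exact prefactors. The lower bound comes from a sharp interpolation inequality. The upper bound is the harder half: it uses a cascade of blisters, and a proof that finite networks are dense in energy, obtained by representing a network as a martingale.
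\end{abstract}

\section{Introduction}

Thin films deposited on a substrate are often in compression, and they often respond by debonding. In many experiments the detached region is a web of narrow blisters, separated by cells that remain attached \cite{GO,Faou}. Two variational questions stand out (see the introduction of \cite{BeK}): which blister patterns lower the energy most, and by how much?

In this paper we reduce both questions to a parameter-free problem about networks of curves. We use the model of Bourne, Conti, and M\"uller \cite{BCM}, in which a film of thickness $\sigma$ pays $\gamma$ per unit debonded area. For a film clamped along the boundary of a convex domain $\Omega$, and for $\sigma^{1/2}\ll\gamma\ll\sigma^{-1}$, we prove that
\begin{equation}\label{main}
\inf E_{\sigma,\gamma}=\bigl(3\pi^{2/3}F_\Omega+o(1)\bigr)(\sigma\gamma)^{2/3},
\qquad F_\Omega=\min\int_J\theta^{1/3}\,d\Hm .
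\end{equation}
The minimum is over networks $J$, carrying an absorbed length $\theta$, that relieve all the compression. Formula \eqref{main} follows from a $\Gamma$-convergence theorem, which also describes the low-energy states. They converge along subsequences to optimal networks. They spend two thirds of their energy on debonding, one third on bending, and a vanishing fraction on stretching.

\subsection{Context}

When the debonded region is prescribed, the minimum energy is of order $\sigma$. This was proved by Ben Belgacem, Conti, DeSimone, and M\"uller \cite{BCDM} and by Jin and Sternberg \cite{JS}. Bourne, Conti, and M\"uller \cite{BCM} made the debonded region an unknown. For a rectangle clamped along one side they proved the lower bound $c(\sigma\gamma)^{2/3}$ when $\sigma^{1/2}\le\gamma\le\sigma^{-1}$. Their upper bounds in this range, based on nearly parallel folds, are $C\sigma^{1/2}\gamma^{5/8}$ for $\gamma<\sigma^{-4/9}$ and $C(\sigma\gamma)^{2/5}$ for larger $\gamma$. They left the gap as an open problem. Our test functions are admissible in their setting, so \eqref{main} shows that the exponent in their lower bound is correct. Our subject is the finer question of the prefactor and the limiting pattern.

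Our strategy has parallels in the work of Bella and Kohn on a stretched annulus \cite{BK}. They read off from a convex relaxed problem how much length must be wasted, and they waste exactly that amount with one-dimensional profiles. A cascade at the edge of the wrinkled region avoids a logarithmic loss, and interpolation against the bending energy gives an ansatz-free lower bound. A $\Gamma$-convergence approach to that problem appears in \cite{Mar}. In \cite{BK} the relaxed minimizer is unique and can be analyzed by ODE methods. Here it is far from unique, and the selection among relaxed minimizers is the whole problem.

We borrow several tools. The cube-root law for a single straight blister is classical (see, e.g., \cite{Vella}). Bedrossian and Kohn \cite{BeK} built a lattice of blisters on a compliant substrate from piecewise affine crossings, smoothed by the ridge construction of Conti and Maggi \cite{CM} (see also \cite{Ven,Viz}). Our Lemma~\ref{cross} follows that method. The limit functional resembles those of branched transport, where polyhedral approximation is well understood \cite{Xia,CDMS}. Our constraint, however, is of second order and includes a sign condition. The connection between such constraints, systems of beams, and martingales appears in work of Bo\l botowski and Bouchitt\'e \cite{BB}. Lemma~\ref{super} is a variant of the superposition principle of Figalli and Trevisan \cite{Fig,Tre}.

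\subsection{The main idea}

In the relaxed problem the wasted length is a nonnegative matrix-valued measure. Debonding is expensive, so this measure concentrates on curves. On each line crossing a blister, Wirtinger's inequality bounds the wasted length in terms of the bending energy and the debonded length. This gives the lower bound with the sharp constant.

For the upper bound we place an optimal one-dimensional blister along each curve. A general admissible network may be dense in $\Omega$, so we must first replace it by a locally finite one. One cannot just delete the small branches: repairing the resulting incompatibility could require negative wasted length. We observe instead that the network is the expected quadratic variation of a planar martingale. Sampling the martingale at stopping times and joining the samples by segments preserves both compatibility and sign. We choose the times so that most steps follow the large branches. The remaining steps are made cheap by a counting argument from linear programming.

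Near $\partial\Omega$ the network must refine, and we use a dyadic cascade. Each generation contains junctions. Treated naively, they cost $\sigma$ per generation, hence $\sigma|\log\sigma|$ in total. We remove the logarithm by narrowing the blisters near each junction. This lets us reach the whole range $\gamma\gg\sigma^{1/2}$.

Section~\ref{sec-model} presents the model. Section~\ref{sec-rel} defines the limit problem and proves the density theorem. Section~\ref{sec-main} states the main result and proves the upper and lower bounds. Section~\ref{sec-disc} lists some open questions, and the Appendix contains two auxiliary lemmas.

We write $e(v)=\frac12(\nabla v+\nabla v^T)$, and call $v$ \emph{rigid} if $e(v)=0$. The cofactor of a symmetric $2\times2$ matrix is its conjugate by a rotation through $\pi/2$.

\section{The model}\label{sec-model}

Let $\Omega\subset\R^2$ be bounded, open, and convex, with $0\in\Omega$. The film has in-plane displacement $u\in H^1_0(\Omega;\R^2)$ and height $w\in H^2_0(\Omega)$, with $w\ge0$. Its strain is $\nabla u+\nabla u^T+\nabla w\otimes\nabla w-I$. In terms of $v=x-2u$, the energy of \cite{BCM} is
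\[
E_{\sigma,\gamma}(v,w)=\int_\Omega|\nabla w\otimes\nabla w-e(v)|^2\,dx+\sigma^2\int_\Omega|\nabla^2w|^2\,dx+\gamma\,|\{w>0\}| .
\]
The three terms are the membrane, bending, and debonding energies. We set $v=x$ and $w=0$ outside $\Omega$.

The natural energy scale and blister width are
\[
\kappa=(\sigma\gamma)^{2/3},\qquad\delta=(\sigma^2/\gamma)^{1/3},\qquad\text{so that}\quad\sigma^2=\kappa\delta^2,\quad\gamma=\kappa/\delta .
\]
We consider sequences of parameters with
\begin{equation}\label{regime}
\kappa\to0,\qquad\sigma/\kappa\to0 .
\end{equation}
This is the range $\sigma^{1/2}\ll\gamma\ll\sigma^{-1}$. Note that $\delta^2/\sigma=\sigma/\kappa\to0$.

Besides Korn's inequality we use three standard facts.
\begin{itemize}
\item[(a)] On a simply connected open set, a symmetric matrix field $N$ equals $e(v)$ for some $v$ if and only if $\dd\cof N=0$. Here $v\in L^1_{\rm loc}$ if $N$ is a measure, and $v\in H^1_{\rm loc}$ if $N\in L^2_{\rm loc}$ \cite{Tem}.
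\item[(b)] Fields supported in a fixed compact set, whose symmetric gradients are bounded as measures, are precompact in $L^1$ \cite{Tem}.
\item[(c)] If $e(v)\ge0$ on $\R^2$, then $v$ is monotone and belongs to $BV_{\rm loc}$ \cite{AA}.
\end{itemize}

\section{The relaxed problem}\label{sec-rel}

Weak limits of $\nabla w\otimes\nabla w$ are nonnegative, so the relevant relaxed states are those with $e(v)\ge0$. We single out the ones that waste length only on curves.

Let $\N$ be the set of $v\in BV_{\rm loc}(\R^2;\R^2)$ such that $v=x$ outside $\Omega$ and
\[
e(v)\llcorner\overline\Omega=\theta\,\nu\otimes\nu\,\Hm\llcorner J,\qquad\theta\ge0 .
\]
Here $J\subset\overline\Omega$ is the jump set and $\nu$ is its normal, so the jump of $v$ is $\theta\nu$. We define
\[
F(v)=\int_J\theta^{1/3}\,d\Hm\quad\text{for }v\in\N,\qquad F(v)=\infty\quad\text{otherwise.}
\]

We call $v\in\N$ \emph{regular} if it has the following three properties, with constants that may depend on $v$.
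\begin{itemize}
\item[(R1)] $J$ is a union of segments (edges), locally finite in $\Omega$, which meet only at their endpoints (vertices). On each edge $\theta$ is affine and not identically zero.
\item[(R2)] Call an edge at a vertex $p$ \emph{loaded} if its $\theta$ is positive at $p$. The loaded edges at $p$ form at most two pairs. The edges of a pair have opposite directions and the same $\theta(p)$.
\item[(R3)] Each vertex $p$ has a size $\ell_p$, a power of two comparable to $\dist(p,\partial\Omega)$. After lengths and $\theta$ are divided by $\ell_p$, the edges at $p$ form one of finitely many configurations. At most $C/\ell$ vertices have size $\ell$. The distance between disjoint edges is at least $c$ times the length of either. Finally, $|v-x|\le C\dist(x,\partial\Omega)$.
\end{itemize}

\begin{theorem}\label{thm-dens}
If $F(v)<\infty$, there are regular $v_j\in\N$ with $v_j\to v$ in $L^1(\Omega)$ and $\limsup F(v_j)\le F(v)$.
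\end{theorem}

The proof has three parts. We construct a cascade near the boundary (Lemma~\ref{cascade}). We approximate the interior part by a finite network (Lemma~\ref{finite}). Then we simplify the vertices.

\subsection{Networks and beams}

A \emph{network} is a finite measure $M=\theta\,\tau\otimes\tau\,\Hm\llcorner J$, where $J$ is countably rectifiable with unit tangent $\tau$, and $\theta\ge0$. Its mass is $|M|=\int\theta\,d\Hm$. Its cost $F(M)=\int\theta^{1/3}d\Hm$ is subadditive in $M$.

Each $v\in\N$ gives a network $M_v=\cof e(v)\llcorner\overline\Omega$, with $\dd M_v=0$ in $\Omega$. Suppose $M'$ is a network such that $M'-M_v$ has compact support in $\Omega$ and $\dd(M'-M_v)=0$. By (a), (c), and the convexity of $\Omega$, we have $M'=M_{v'}$ for some $v'\in\N$ equal to $v$ near $\partial\Omega$. By (b), $v'\to v$ in $L^1$ when $M'\rightharpoonup M_v$. So we may work directly with networks.

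The \emph{beam} $B_{x,y}$ is the network on the segment $[x,y]$ with $\theta(z)=|z-y|$. By Taylor's formula and direct integration,
\begin{equation}\label{beam}
\int\nabla^2\varphi:dB_{x,y}=\varphi(y)-\varphi(x)-\nabla\varphi(x)\cdot(y-x),\qquad F(mB_{x,y})\le m^{1/3}|x-y|^{4/3}.
\end{equation}
A \emph{finite network} is a finite positive combination of beams. A \emph{martingale plan} is a summable family $P(x,y)\ge0$ with $\sum_yP(x,y)(y-x)=0$ for each $x$. We put $M[P]=\sum P(x,y)B_{x,y}$. By \eqref{beam}, $\dd M[P]$ is the second marginal of $P$ minus the first.

\subsection{A cascade at the boundary}

\begin{lemma}\label{cascade}
Let $U=\Omega$, or $U=\Omega\setminus\lambda\overline\Omega$ with $0<\lambda<1$. Let $\rho(x)=\dist(x,\R^2\setminus U)$. There is a field $v_U$ with $|v_U-x|\le C\rho$ and
\[
\cof e(v_U)=I\,1_{\R^2\setminus U}\,dx+M_U,\qquad F(M_U)\le C\int_U\rho^{-2/3}dx,
\]
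where $C$ is universal. The network $M_U$ satisfies {\rm(R1)--(R3)} with $U$ in place of $\Omega$.
\end{lemma}

\begin{proof}
We take $v_U=(\partial_1\psi,-\partial_2\psi)$, so that $e(v_U)=\operatorname{diag}(\partial_{11}\psi,-\partial_{22}\psi)$. We need $\psi$ to be convex in $x_1$, concave in $x_2$, and piecewise bilinear in $U$.

For $k\in\mathbb Z$ let $\ell=2^{-k}$, and let $q_k$ be the piecewise linear interpolant of $t^2/2$ on $\ell\mathbb Z$. Put $\psi_k=q_k(x_1)-q_k(x_2)$ and $h_k=q_k-q_{k+1}$. The sawtooth $h_k$ vanishes on $\ell\mathbb Z$, and has slopes $\pm\ell/4$ and height $\ell^2/8$.

Give an edge of the grid $\ell\mathbb Z^2$ the value $1$ if $\rho\ge100\ell$ on it, and the value $0$ otherwise. In each column of the grid let $c_k^1$ be the function of $x_2$ that linearly interpolates the values of the horizontal edges. Define $c_k^2$ in the same way from rows and vertical edges. Set
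\[
\Pi_k=c^1_k\,h_k(x_1)-c^2_k\,h_k(x_2).
\]
This function is continuous, is bilinear on the squares of side $\ell/2$, and satisfies $|\nabla\Pi_k|\le C\ell$. It vanishes where $\rho\le98\ell$ and equals $\psi_k-\psi_{k+1}$ where $\rho\ge102\ell$.

We claim that $\psi_{k+1}+\Pi_k$ is convex in $x_1$. At the middle of a column its slope jumps by $(1-c_k^1)\ell/2\ge0$. Between two columns it jumps by at least $\ell/2-(2/\ell)(\ell^2/8)=\ell/4$. Concavity in $x_2$ follows in the same way.

Near any point, $\psi_{n+1}+\sum_{k\le n}\Pi_k$ equals $\psi_{k+1}+\Pi_k$ for some $k\le n$. So these functions are convex in $x_1$ and concave in $x_2$, and so is their limit
\[
\psi=\tfrac12(x_1^2-x_2^2)+\textstyle\sum_k\Pi_k .
\]
Summing the gradient bounds gives $|v_U-x|\le C\rho$. In particular $v_U$ has no jump on $\partial U$, and $e(v_U)$ does not charge $\partial U$.

Where $51\ell<\rho<196\ell$ we have $\psi=\psi_{k+1}+\Pi_k$. There the network lies on the grid of side $\ell/2$ and contains the grid of side $\ell$. Along each grid line $\theta$ is continuous, piecewise affine, and at most $C\ell$. Only finitely many local patterns occur. This gives (R1)--(R3). Each square costs at most $C\ell^{4/3}$, which gives the bound on $F(M_U)$.
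\end{proof}

\subsection{Approximation by finite networks}

\begin{lemma}\label{finite}
Let $M$ be a compactly supported network with $F(M)<\infty$. Suppose $f=\dd M$ is a finite sum of point masses. Then there are finite networks $M_j$, supported in the convex hull of the support of $f$, with
\[
\dd M_j=f,\qquad M_j\rightharpoonup M,\qquad\limsup F(M_j)\le F(M).
\]
\end{lemma}

\begin{proof}
We have $\int df=0$ and $\int|x|^2df=2|M|$. Unless $M=0$, we may therefore normalize so that $f=\beta-\alpha$, with $\alpha,\beta$ finitely supported probability measures. Lemma~\ref{super} gives a bounded continuous martingale $X$, with initial law $\alpha$ and final law $\beta$, such that
\begin{equation}\label{occ}
\int\Phi:dM=\frac12\,\Ex\int_0^\infty\Phi(X):d\langle X\rangle
\end{equation}
for all bounded Borel $\Phi$. Being a conditional expectation of $X_\infty$, it stays in the convex hull of the support of $\beta$. In this proof $C$ is universal, and distances to squares and arcs are measured in the maximum norm.

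\medskip\noindent{\bf Step 1:} \emph{The grid.} Fix $K\ge8$ and $\eta>0$. By rectifiability and the Vitali covering theorem there is a finite union $\Gamma$ of disjoint compact $C^1$ arcs with
\[
\int_{J\setminus\Gamma}\theta^{1/3}d\Hm\le\eta .
\]
We may arrange that each arc is a graph of slope at most $2$ over a designated coordinate axis. Let $r$ be so small that distinct arcs are more than $100r$ apart.

Let $L^{i,c}$ be the local time of the coordinate $X^i$ at level $c$, normalized as in \cite[Ch.~VI]{RY}. Apply the occupation times formula to the right side of \eqref{occ} and the coarea formula to the left side. For almost every $c$ we get
\begin{equation}\label{slice}
\Ex\int\varphi(X)\,dL^{i,c}=2\sum_{x\in J,\ x_i=c}\varphi(x)\,\theta(x)\,|\tau_i(x)|\qquad\text{for all Borel }\varphi\ge0 .
\end{equation}
By averaging over translations we find a square grid $\mathcal G$ of side $r$ whose lines all satisfy \eqref{slice}, and for which
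\begin{equation}\label{grid}
r\sum_{J\cap\mathcal G}\theta\le C|M|,\qquad r\sum_{J\cap\mathcal G}\theta^{1/3}\le CF(M),\qquad r\sum_{(J\setminus\Gamma)\cap\mathcal G}\theta^{1/3}\le C\eta .
\end{equation}

\medskip\noindent{\bf Step 2:} \emph{The stopping times.} For each grid line take a unit Poisson process, independent of $X$ and of the others, and run it with the clock $(K/r)L^{i,c}$. Call its jump times \emph{marks}. The process $X$ remains a martingale when the marks are added to the filtration. By \eqref{slice}, marks occur only when $X\in J\cap\mathcal G$, and the expected number at a point $x$ is at most $4K\theta(x)/r$.

Suppose $X^i=c$ at a stopping time $T$. By Tanaka's formula,
\[
\bigl(1+\tfrac Kr|X^i_t-c|\bigr)\,1_{\{\text{this line produces no mark in }(T,t]\}}
\]
is a martingale for $t\ge T$. Hence, conditionally on the past,
\begin{equation}\label{star}
\mathbb P\bigl(X^i\text{ reaches }\{c-r,c+r\}\text{ before this line produces a mark}\bigr)\le1/K .
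\end{equation}

On arcs designated as graphs over the $x_1$-axis we discard the marks produced by horizontal lines. On the other arcs we discard those produced by vertical lines. The remaining marks are called \emph{stops}. Stops on $\Gamma$ lie in the finite set $Z$ where the arcs meet the lines of their own family.

We claim that, from any stopping time and for all integers $j\ge0$,
\begin{equation}\label{tail}
\mathbb P\bigl(X\text{ reaches distance }12jr\text{ from its starting point before the next stop}\bigr)\le(4/K)^j .
\end{equation}
By iteration it suffices to treat $j=1$. The square of radius $12r$ meets at most one arc, say a graph over the $x_1$-axis. To move $2r$ horizontally, $X$ must hit the nearest vertical line on that side and pass it by $r$. By \eqref{star}, doing so without a stop has probability at most $2/K$. Otherwise $X$ stays in a vertical strip of width $4r$, in which the arc meets at most nine horizontal lines. So among the first ten lines above the starting point there is one whose marks in the strip are all retained. The same holds below. To leave the square, $X$ must pass one of these two lines by $r$. This contributes at most $2/K$ and proves \eqref{tail}.

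\medskip\noindent{\bf Step 3:} \emph{The plan.} Sample $X$ at time $0$, at the stops, and at time $\infty$. Let $P(x,y)$ be the expected number of steps from $x$ to $y$. By optional stopping, $P$ is a martingale plan. Its marginals are $\alpha+\Lambda$ and $\beta+\Lambda$, where $\Lambda(x)\le4K\theta(x)/r$ is the expected number of stops at $x$. Thus $\dd M[P]=f$.

Put $m=\alpha+\beta+\Lambda$. By \eqref{grid}, $r^3\sum_xm(x)\to0$ as $r\to0$. By \eqref{tail},
\begin{equation}\label{weak}
\sum P(x,y)(|x-y|+r)^3\le Cr^3\sum_xm(x),\qquad
\Bigl|\int\Phi:d(M[P]-M)\Bigr|\le C\|\nabla\Phi\|_\infty\,r^3\sum_xm(x).
\end{equation}
For the second estimate, freeze $\Phi$ at the start of each step. Both integrals then become $\frac12\sum P(x,y)\,\Phi(x):(y-x)\otimes(y-x)$. The expected error per step is at most $C\|\nabla\Phi\|_\infty r^3$, by \eqref{tail} and the Burkholder--Davis--Gundy inequality.

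Call a step \emph{good} if its endpoints are equal or consecutive points of $Z$ on one arc, and \emph{bad} otherwise. For a half-open grid square $Q$, let $p(x,Q)$ be the mass of the bad steps from $x$ into $Q$. Let $j=j(x,Q)$ be the integer part of $\dist(x,Q)/(12r)$. For given $x$ and $j$ there are at most $C(1+j)$ such squares. By \eqref{tail},
\[
p(x,Q)\le(4/K)^jm(x).
\]

We need a better bound when $x\in Z$ and $j\le1$. A bad step from $x$ into $Z\cap Q$ ends on the same arc, at least two lines of its family away. The path must then either reach distance $24r$ from $x$, or perform the event in \eqref{star} twice in succession. Therefore
\[
p(x,Q)\le CK^{-2}m(x)+m(Q\setminus Z).
\]
Each $Q$ has $j\le1$ for at most $C$ points of $Z$. Summing these bounds and using \eqref{grid}, we find that
\begin{equation}\label{Sigma}
\begin{aligned}
\Sigma&:=r^{4/3}\Bigl(\sum_{x,Q}(1+j)^{4/3}p(x,Q)^{1/3}+\sum_{x\notin Z}m(x)^{1/3}\Bigr)\\
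&\le Cr^{4/3}\Bigl(K^{-2/3}\sum_{x\in Z}m(x)^{1/3}+\sum_{x\notin Z}m(x)^{1/3}\Bigr)
\le CK^{-1/3}F(M)+CK^{1/3}\eta+o(1)
\end{aligned}
\end{equation}
as $r\to0$.

We may assume that $P$ has finite support. Indeed, keep only the stops located in a finite set containing $Z$, and let this set increase to contain all of $J\cap\mathcal G$. The resulting plans are martingale plans with the same $f$ and with marginals at most $m$. They converge to $P$ in $\ell^1$, since the number of stops is integrable. Only finitely many squares occur and $\sum m^{1/3}<\infty$, so $\Sigma$ converges too. Thus \eqref{weak} and \eqref{Sigma} persist, up to arbitrarily small errors.

\medskip\noindent{\bf Step 4:} \emph{The bad steps.} Let $\bar y(x,Q)\in\overline Q$ be the barycenter of the endpoints of the bad steps from $x$ into $Q$. Replace these steps by one step from $x$ to $\bar y(x,Q)$, followed by steps from $\bar y(x,Q)$ to the original endpoints.

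In each $Q$ the second stage is a martingale plan from the masses $p(x,Q)$ to some masses $q(y)$. By Lemma~\ref{sparse} we can replace it by a martingale plan $P_Q$ with the same marginals and
\[
\sum P_Q^{1/3}\le3\sum_xp(x,Q)^{1/3}+\sum_{y\in Q}q(y)^{1/3}.
\]
For $y\notin Z$ we have $q(y)\le m(y)$. The square contains at most one $y\in Z$, and for it $q(y)^{1/3}\le\sum_xp(x,Q)^{1/3}$. By \eqref{beam}, the two stages together cost at most $C\Sigma$.

Let $M_r$ be the resulting finite network, including the good steps. It satisfies $\dd M_r=f$, so $|M_r|=|M|$. For each $Q$ the old and new beams have the same double divergence. Testing with quadratic polynomials shows that they have the same total matrix mass. Freezing $\Phi$ at a point of $Q$ and using \eqref{weak}, we conclude that $M_r\rightharpoonup M$.

\medskip\noindent{\bf Step 5:} \emph{The good steps.} Their beams lie on a polygon $\Gamma_r$ inscribed in $\Gamma$. Let $\theta_r$ be their total density. Then $\Hm\llcorner\Gamma_r\rightharpoonup\Hm\llcorner\Gamma$. Since $M_r\rightharpoonup M$, every weak limit of $\theta_r\Hm\llcorner\Gamma_r$ is at most $\theta\Hm\llcorner\Gamma$. For continuous $\zeta>0$ we have $\theta_r^{1/3}\le\frac13\zeta^{-2}\theta_r+\frac23\zeta$. Hence
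\[
\limsup_{r\to0}\int_{\Gamma_r}\theta_r^{1/3}d\Hm\le\inf_\zeta\int_\Gamma\bigl(\tfrac13\zeta^{-2}\theta+\tfrac23\zeta\bigr)d\Hm=\int_\Gamma\theta^{1/3}d\Hm .
\]
Altogether $\limsup_{r\to0}F(M_r)\le(1+CK^{-1/3})F(M)+CK^{1/3}\eta$. To finish, choose $K$ large, then $\eta$ small, then $r$ small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-dens}}

\noindent{\bf Step 1:} \emph{The boundary.} For $\lambda<1$ let $U=\Omega\setminus\lambda\overline\Omega$ and $v'(x)=\lambda v(x/\lambda)+v_U(x)-x$. Then $v'\in\N$, and $v'\to v$ in $L^1$ as $\lambda\to1$. By Lemma~\ref{cascade},
\[
F(v')\le F(v)+F(M_U),\qquad F(M_U)\le C(1-\lambda)^{1/3}.
\]

\medskip\noindent{\bf Step 2:} \emph{The interior.} An edge $[p,q]$ of $M_U$ carries the network $(\theta(p)B_{p,q}+\theta(q)B_{q,p})/|p-q|$. Call the sum of the beams starting at $p$ the \emph{star} of $p$. By (R2) and \eqref{beam}, the double divergence of a star is a finite sum of point masses.

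Let $M_{\rm out}$ be the sum of the stars of all vertices in a thin neighborhood of $\partial\Omega$. Then $M_{\rm in}=M_{v'}-M_{\rm out}$ is a network with compact support in $\Omega$, and it satisfies the hypotheses of Lemma~\ref{finite}. Replace it by the finite networks $M_j$ of that lemma. These lie in $\Omega$ by convexity, and
\[
\limsup F(M_j+M_{\rm out})\le F(v')+F(M_U).
\]
After subdividing at intersections, $M_j+M_{\rm out}$ satisfies (R1) and (R3). It satisfies (R2) at all but finitely many vertices.

\medskip\noindent{\bf Step 3:} \emph{The vertices.} Let $\tau_i$ be the outward directions of the edges at a vertex $p$. The jumps around $p$ add up to zero, so $\sum\theta_i(p)\tau_i=0$. In particular (R2) holds if at most two edges are loaded.

If three or more are loaded, two of them make an angle less than $\pi$. Label them $1,2$. For small $\epsilon$ put $y_i=p+\epsilon\tau_i$, $m_i=\theta_i(p)/\epsilon$, and $\bar y=(m_1y_1+m_2y_2)/(m_1+m_2)$. Replace
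\[
m_1B_{p,y_1}+m_2B_{p,y_2}\qquad\text{by}\qquad(m_1+m_2)B_{p,\bar y}+m_1B_{\bar y,y_1}+m_2B_{\bar y,y_2}.
\]
By \eqref{beam} the double divergence is unchanged. The density left on $[p,y_i]$ is affine, vanishes at $p$, and is nonnegative. The mass and the cost change by $O(\epsilon)$, and the number of loaded edges at $p$ decreases.

Each new vertex is a point where the chord $[y_1,y_2]$ meets a ray from $p$. There $\theta$ is continuous along both lines, so (R2) holds. Finitely many such replacements, with successively smaller $\epsilon$, give a regular field. A diagonal argument completes the proof. \qed

\section{The $\Gamma$-convergence result}\label{sec-main}

\begin{theorem}\label{thm-main}
Let $(\sigma_n,\gamma_n)$ satisfy \eqref{regime}, and write $E_n=E_{\sigma_n,\gamma_n}$.
\begin{itemize}
\item[(i)] If $F(v)<\infty$, there are admissible $(v_n,w_n)$ with $v_n\to v$ in $L^1(\Omega)$ and
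\[
\limsup\kappa_n^{-1}E_n(v_n,w_n)\le3\pi^{2/3}F(v).
\]
\item[(ii)] If $E_n(v_n,w_n)\le C\kappa_n$, then $(v_n)$ is precompact in $L^1(\Omega)$. If also $v_n\to v$, then
\[
\liminf\kappa_n^{-1}E_n(v_n,w_n)\ge3\pi^{2/3}F(v).
\]
\end{itemize}
\end{theorem}

\begin{cor*}
The minimum $F_\Omega$ of $F$ is attained, $0<F_\Omega<\infty$, and \eqref{main} holds. Suppose $E_n(v_n,w_n)\le\inf E_n+o(\kappa_n)$. Then every $L^1$ limit point of $v_n$ minimizes $F$. The membrane, bending, and debonding energies make up fractions of the total that tend to $0$, $1/3$, and $2/3$. In particular
\[
|\{w_n>0\}|=\bigl(2\pi^{2/3}F_\Omega+o(1)\bigr)(\sigma_n^2/\gamma_n)^{1/3}.
\]
\end{cor*}

\subsection{The upper bound}

We need two building blocks: a blister along an edge, and a crossing of two blisters. Near an edge we use a coordinate $y$ along it and a coordinate $t$ across it.

\begin{lemma}\label{tube}
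Let $\mathcal I$ be an open interval and $a>0$ a continuous function on it. Let $w\in W^{2,\infty}_{\rm loc}(\mathcal I\times\R)$ be even in $t$ and vanish for $|t|\ge a(y)$. Suppose $\theta(y)=\int w_t^2\,dt$ is affine. Let $v$ be rigid on each side of $\{t=0\}$, with jump $\theta e_t$. Then
\[
\Sr[w](y,t):=-2\int_{-\infty}^t(t-t')\det\nabla^2w(y,t')\,dt'
\]
vanishes for $|t|\ge a(y)$. Moreover there is $\tilde v\in H^1_{\rm loc}$, equal to $v$ for $|t|>a(y)$, with
\[
\nabla w\otimes\nabla w-e(\tilde v)=\Sr[w]\,e_y\otimes e_y .
\]
If $\theta>0$ and $w=\sqrt\theta\,W$, then
\begin{equation}\label{mod}
|\Sr[w]|\le\theta\,|\Sr[W]|+4a|\theta'|\int|W_yW_{tt}-W_tW_{yt}|\,dt+\frac{\theta'^2}{4\theta}W^2 .
\end{equation}
\end{lemma}

\begin{proof}
We start from the identity
\[
\dd\cof(\nabla w\otimes\nabla w)=(w_t^2)_{yy}-2(w_yw_t)_{yt}+(w_y^2)_{tt}=-2\det\nabla^2w .
\]
Integrating in $t$ gives $\int\det\nabla^2w\,dt=-\theta''/2=0$. The first moment in $t$ vanishes by symmetry. So $\Sr[w]$ has the stated support.

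Since $\Sr[w]_{tt}=-2\det\nabla^2w$, fact (a) provides $\tilde v$. We may symmetrize so that $\tilde v\cdot e_y$ is even in $t$ and $\tilde v\cdot e_t$ is odd. On the two sides of the blister $\tilde v$ is rigid. The difference of these two rigid fields, evaluated on $\{t=0\}$, has no tangential component, and its normal component is $\int w_t^2dt=\theta$. A rigid field is determined by its values on a segment. So $\tilde v=v$ on both sides after adding a rigid field.

Finally, $\theta''=0$ gives
\[
\det\nabla^2w=\theta\det\nabla^2W+\theta'(W_yW_{tt}-W_tW_{yt})-\frac{\theta'^2}{4\theta}(WW_t)_t ,
\]
and \eqref{mod} follows by integrating twice.
\end{proof}

\begin{lemma}\label{cross}
Fix two distinct lines through the origin, with unit normals $\nu_1,\nu_2$, and fix $\theta_1,\theta_2>0$. For large $R$ there are a Lipschitz $v^R$ and a smooth $w^R\ge0$ on $\R^2$ with $w^R+|\nabla w^R|\le C$ and
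\[
\int_{\R^2}|\nabla w^R\otimes\nabla w^R-e(v^R)|^2\le CR^{-3},\qquad\int_{|x|<2R}|\nabla^2w^R|^2\le CR .
\]
Outside a fixed disc, $w^R$ and the strain are supported in strips of bounded width around the four half-lines. In each of these arms $w^R$ is even in $t$, the strain is a multiple of $e_y\otimes e_y$, and
\begin{equation}\label{arm}
\int(w^R_t)^2dt=\theta_i,\qquad\int\Bigl(\int|w^R_yw^R_{tt}-w^R_tw^R_{yt}|\,dt\Bigr)^2dy\le C .
\end{equation}
For $y\ge R$ the profile of an arm depends on neither $y$ nor $R$.
\end{lemma}

\begin{proof}
{\bf Step 1:} \emph{A strain-free crossing.} Let $k=1+\sqrt2$, so that $k^2-2k=1$. In the octant $0\le x_1\le x_2$ put $z=k^2x_2-2kx_1$ and
\[
(v^\square,w^\square)=\begin{cases}
\bigl((x_1,z),\ \sqrt2+x_1-kx_2\bigr)&\text{if }z\le1,\\
\bigl((x_1,1),\ 1-x_1\bigr)&\text{if }z\ge1,\ x_1\le1,\\
\bigl((1,1),\ 0\bigr)&\text{if }x_1\ge1 .
\end{cases}
\]
The pieces agree on their common boundaries, and each satisfies $e(v^\square)=\nabla w^\square\otimes\nabla w^\square$. The first piece is a triangle with heights $\sqrt2,1,0$ at its corners, so $w^\square\ge0$. We have $v_1^\square=0$ on $\{x_1=0\}$ and $v^\square_1=v^\square_2$ on the diagonal. So the symmetries of the square extend the pair continuously to $\R^2$.

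Let $A$ be the matrix with rows $\theta_i\nu_i/2$, and set $\hat v(x)=A^Tv^\square(Ax)$ and $\hat w(x)=w^\square(Ax)$. This piecewise affine pair is again strain-free. Outside a disc, each of its arms is a symmetric tent with $\int\hat w_t^2dt=\theta_i$.

\medskip\noindent{\bf Step 2:} \emph{Smoothing one crease.} Choose a smooth even $G\ge|\xi|$ with $G=|\xi|$ for $|\xi|\ge1$ and $\int_{-1}^1G'^2=2$. (Add a suitable multiple of a nonnegative bump to a convex smoothing of $|\xi|$.) Put $H_0=G-\xi G'$, and define functions $H_1,H_2$ supported in $[-1,1]$ by
\[
H_1'=G'^2-1,\qquad H_2'=2G'H_0-H_1+\xi H_1' .
\]
This is possible because the first right side is even with integral zero, and the second is odd.

Near a crease $\{t=0\}$ we have $\hat w=l+c|t|$ with $l$ affine. Given a width $s(y)$, set $\xi=t/s$, $\phi=c(sG(\xi)-|t|)$, and
\[
w=\hat w+\phi,\qquad v=\hat v+2\phi\nabla l+c^2\bigl(ss'H_2(\xi)\,e_y+sH_1(\xi)\,e_t\bigr).
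\]
Nothing changes for $|t|\ge s$. Differentiating, we find
\begin{equation}\label{ridge}
\nabla w\otimes\nabla w-e(v)=c^2\bigl[s'^2(H_0^2-H_2+\xi H_2')-ss''H_2\bigr]e_y\otimes e_y .
\end{equation}

\medskip\noindent{\bf Step 3:} \emph{The widths.} On each crease fix a smooth positive function $h$ that equals the distance to each endpoint near that endpoint. On the unbounded creases let $h$ equal the arm coordinate $y$ outside a fixed disc. Put $s=c_0\zeta(h/R)$. Here $\zeta$ is smooth and nondecreasing on $(0,\infty)$, with $\zeta(z)=z^{2/3}$ for $z\le1/2$ and $\zeta=1$ for $z\ge1$. Then
\[
|s'|\le Cs/h,\qquad|s''|\le Cs/h^2,\qquad s\le Cc_0\min\{h,1\}\quad\text{where }h\ge R^{-2}/4 .
\]
For small $c_0$ the modified regions are therefore disjoint outside the discs of radius $R^{-2}/2$ around the endpoints. In these regions $|\nabla v|+|\nabla w|\le C$ and $|\nabla^2w|\le C/s$.

The height stays nonnegative there. If $c>0$ it has increased. If $c<0$, then $\hat w$ is affine along the crease and cannot vanish at an interior point of it. So $\hat w\ge c_1\min\{h,1\}$ on the crease, which dominates the changes of order $s$.

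By \eqref{ridge}, the membrane energy of a crease is at most
\[
C\int_{h\le R}s^5h^{-4}\,dy\le CR^{-10/3}\int_0^Rh^{-2/3}dh\le CR^{-3}.
\]
Its contribution to $\int_{|x|<2R}|\nabla^2w|^2$ is at most $C\int s^{-1}dy\le CR$.

In the disc of radius $R^{-2}$ around an endpoint $p$, use a cutoff to interpolate $(v,w)$ to the constant $(\hat v(p),\hat w(p))$. This keeps $w\ge0$. It adds at most $CR^{-4}$ and $C$ to the two integrals.

On the arms, our choice of $s$ preserves evenness, and the normalization of $G$ preserves $\int w_t^2dt$. The inner integral in the second part of \eqref{arm} is at most $C|s'|$, and $\int s'^2dy\le C/R$.
\end{proof}

We now prove Theorem~\ref{thm-main}(i). By Theorem~\ref{thm-dens} and a diagonal argument we may assume that $v$ is regular. We fix $\eta>0$, let constants depend on $v$ and $\eta$, and omit the index $n$.

\medskip\noindent{\bf Step 1:} \emph{Profile and widths.} Let $g(\xi)=(1+\cos\pi\xi)/\pi$ for $|\xi|\le1$, and $g=0$ otherwise. Then $\int g'^2=1$ and $\int g''^2=\pi^2$. At scale $\ell$ the blisters will have relative width
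\[
d(\ell)=\min\bigl\{\delta\ell^{-2/3},\ (\sigma/\ell)^{10/21}\bigr\}.
\]
We use only scales $\ell\ge\ell_0$, where $d(\ell_0)$ is a small fixed constant. Thus $\ell_0$ is comparable to $\min\{\delta^{3/2},\sigma\}$.

Along each edge we take $w=\sqrt\theta\,W$, with $W\ge0$ even in $t$ and $\int W_t^2dt=1$, and we obtain $\tilde v$ from Lemma~\ref{tube}. Away from the network, $w=0$ and $\tilde v=v$. In the middle part of an edge of length $\ell$ we choose
\begin{equation}\label{mid}
W=\sqrt a\,g(t/a),\qquad a(y)=\pi^{2/3}d(\ell)\,\ell^{2/3}\bigl(\theta(y)+\eta\ell\bigr)^{1/3}.
\end{equation}

\medskip\noindent{\bf Step 2:} \emph{The edges near a vertex.} Rescale $x,v,w$ so that the vertex $p$ is at the origin and has size $1$. Put
\[
d=d(\ell_p),\qquad b=d^{11/10},\qquad Y=d^{1/4},\qquad R=Y/b .
\]
We first define a model $(v^0,w^0)$ in which $\theta$ is frozen at its values at the vertex. If two pairs of edges are loaded, take $(v^R(x/b),\sqrt b\,w^R(x/b))$ from Lemma~\ref{cross}. If one pair is loaded, take the straight strain-free blister $w^0=\sqrt{\theta(0)b}\,g(t/b)$. If none is loaded, take zero. In all cases the model has membrane energy at most $CR^{-3}\le Cd^{11/5}$, and $\int_{|x|<2Y}|\nabla^2w^0|^2\le CY/b^2$.

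Choose $C_0$ so large that the blisters defined below are disjoint, and that the model consists only of its arms for $y\ge C_0b/2$. We use three zones along each edge. Throughout, $|\theta'|\le C$, and $\theta$ is at least a constant times the distance to the nearer endpoint.

\emph{The zone $C_0b/2\le y\le Y$.} Take $W=w^0/\sqrt{\theta(0)}$ on loaded edges and $W=\sqrt b\,g(t/b)$ on the others. The strain of the model on an arm is $\Sr[w^0]\,e_y\otimes e_y$, since both have compact support in $t$ and the same second $t$-derivative. By \eqref{arm}, the three terms of \eqref{mod} contribute to the membrane energy at most
\[
CR^{-3},\qquad Cb^2,\qquad Cb\int_b^\infty(b/y)^2dy=Cb^2 .
\]

\emph{The zone $Y\le y\le2Y$.} At $y=Y$ we have $W=\sqrt{a_0}\,g_0(t/a_0)$. Here $a_0$ is a constant multiple of $b$, and $g_0\ge0$ is one of finitely many even profiles supported in $[-1,1]$. Let $\chi(y/Y)$ rise smoothly from $0$ to $1$ across the zone, with $\chi'^2\le C\chi$. Put
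\[
\tilde a=(1-\chi)a_0+\chi a,\qquad W=\sqrt{\tilde a}\,\tilde g(y,t/\tilde a),
\]
where $\tilde g$ is $(1-\chi)g_0+\chi g$, normalized so that $\int\tilde g_\xi^2\,d\xi=1$. Then $cb\le\tilde a\le Cd$ and $\tilde a'^2/\tilde a+|\tilde a''|\le Cd/Y^2$. With $q=|\tilde a'|/\tilde a+1/Y$ we have
\[
|W_y|\le Cq\tilde a^{1/2},\quad|W_{tt}|\le C\tilde a^{-3/2},\quad|W_{yt}|\le Cq\tilde a^{-1/2},\quad|W_{yy}|\le C(q^2+|\tilde a''|/\tilde a)\,\tilde a^{1/2}.
\]
So \eqref{mod} gives $|\Sr[w]|\le Cd/Y^2$, and the membrane energy is at most $Cd^3/Y^3=Cd^{9/4}$.

\emph{The middle of the edge.} We use \eqref{mid} from $y=2Y$ up to the corresponding point at the other end. Here $a$ is comparable to $d$, and $|a'|+|a''|\le Cd$. So $|\Sr[w]|\le Cd/Y$, and the membrane energy is again at most $Cd^{9/4}$. Moreover
\begin{equation}\label{sharp}
\int|\nabla^2w|^2\le\pi^2\int\frac\theta{a^2}\,dy+\frac Cd,\qquad|\{w>0\}|\le2\int a\,dy ,
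\end{equation}
where the main term comes from $w_{tt}$.

\medskip\noindent{\bf Step 3:} \emph{Gluing to the model.} Consider the annulus $C_0b<|x|<2C_0b$. On a loaded edge $w-w^0=(\sqrt{\theta(y)/\theta(0)}-1)w^0$. Hence
\[
|w-w^0|\le Cb^{3/2},\qquad|\nabla(w-w^0)|\le Cb^{1/2},\qquad|\nabla w^0|\le Cb^{-1/2}.
\]
On the other edges $w^0=0$, $w\le Cb$, and $|\nabla w|\le C$. In both cases $\nabla w\otimes\nabla w-\nabla w^0\otimes\nabla w^0$ is bounded. The same is true if $w$ is replaced by a cutoff interpolation between $w^0$ and $w$.

It follows that $\int|e(\tilde v-v^0)|^2\le Cd^{11/5}$ on the annulus. By Korn's inequality, after adding a rigid field to $v^0$ we have $\int|\tilde v-v^0|^2\le Cb^2d^{11/5}$ there. We use the model inside the annulus and interpolate both fields across it. This preserves $w\ge0$.

In summary, the vertex and its edges have membrane energy at most $Cd^{11/5}$. The core and the first two zones satisfy
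\begin{equation}\label{vertex}
\int|\nabla^2w|^2\le CY/b^2=Cd^{-39/20},\qquad|\{w>0\}|\le CdY=Cd^{5/4}.
\end{equation}

\medskip\noindent{\bf Step 4:} \emph{Summing the cascade.} In the original variables, a vertex or edge of size $\ell$ has energy at most
\[
C\bigl(\ell^2d^{11/5}+\sigma^2d^{-2}+\gamma\ell^2d\bigr)\le C\kappa\ell^{4/3}+C\ell^2\min\{1,(\sigma/\ell)^{22/21}\}.
\]
Indeed, $\sigma^2d^{-2}$ equals $\kappa\ell^{4/3}$ or $\ell^2d^{11/5}$, according to which term attains the minimum defining $d(\ell)$. There are at most $C/\ell$ vertices and edges of each dyadic size. Since $22/21>1$, those of size at most $\ell_1$ contribute at most
\[
C\kappa\ell_1^{1/3}+C\sigma .
\]

There are finitely many larger ones. For these $d(\ell)=\delta\ell^{-2/3}$ eventually, because $\delta\ll\sigma^{1/2}$. Their membrane energy is $O(\delta^{11/5})=o(\kappa)$, and the regions in \eqref{vertex} contribute $o(\kappa)$. By \eqref{mid} and \eqref{sharp}, the middle of an edge contributes at most
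\[
\kappa\int\Bigl(\frac{\pi^2\delta^2\theta}{a^2}+\frac{2a}\delta\Bigr)dy+o(\kappa)\le3\pi^{2/3}\kappa\int(\theta+\eta\ell)^{1/3}dy+o(\kappa).
\]

\medskip\noindent{\bf Step 5:} \emph{The boundary condition.} The construction is defined where $\dist(x,\partial\Omega)>C_1\ell_0$. Multiply $\tilde v-x$ and $w$ by a smooth cutoff that rises from $0$ to $1$ between the distances $2C_1\ell_0$ and $3C_1\ell_0$.

In this layer $d$ is of order $1$, so $w\le C\ell_0$ and $|\nabla w|\le C$. Also $\tilde v=v$ on a fixed fraction of each disc of radius $C_1\ell_0/2$, and $|v-x|\le C\ell_0$. Korn's inequality on these discs shows that the mean of $|\tilde v-x|^2$ over the layer is at most $C\ell_0^2$. Hence the energy within distance $3C_1\ell_0$ of $\partial\Omega$ is at most
\[
C\ell_0\bigl(1+\sigma^2\ell_0^{-2}+\gamma\bigr)\le C\bigl(\sigma+\kappa\delta^{1/2}\bigr)=o(\kappa).
\]

The resulting pairs are admissible. Letting $n\to\infty$ and then $\ell_1\to0$, we obtain
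\[
\limsup\kappa_n^{-1}E_n\le3\pi^{2/3}\Bigl(F(v)+\eta^{1/3}\sum_{\rm edges}\ell^{4/3}\Bigr).
\]
The sum is finite by (R3). The fields $v_n$ equal $v$ outside sets whose measure tends to zero, and they are precompact in $L^1$ by part (ii). So $v_n\to v$. Letting $\eta\to0$ along a diagonal sequence proves (i). \qed

\subsection{The lower bound}

We prove Theorem~\ref{thm-main}(ii), passing to subsequences when needed.

\medskip\noindent{\bf Step 1:} \emph{Compactness.} The strains $\nabla w_n\otimes\nabla w_n-e(v_n)$ tend to zero in $L^2(\Omega)$. The boundary condition gives $\int_\Omega\tr e(v_n)=2|\Omega|$, so $\int|\nabla w_n|^2\to2|\Omega|$. Thus $e(v_n)$ is bounded in $L^1(\Omega)$, and (b) gives compactness. If $v_n\to v$, then
\[
e(v)=I\,1_{\R^2\setminus\Omega}\,dx+\mu,
\]
where $\mu\ge0$ is the weak limit of $\nabla w_n\otimes\nabla w_n\,dx$. By (c), $v\in BV_{\rm loc}$.

\medskip\noindent{\bf Step 2:} \emph{One dimension.} Let $w\in H^2(\R)$ be nonnegative with compact support. Let $\mathcal I$ be a component of $\{w>0\}$ and put $m=\int_{\mathcal I}w'^2$. The derivative $w'$ has mean zero on $\mathcal I$ and vanishes at its endpoints. Wirtinger's inequality and the arithmetic-geometric mean inequality give
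\begin{equation}\label{wirt}
\delta^2\int_{\mathcal I}w''^2+\frac{|\mathcal I|}\delta\ge\frac{4\pi^2\delta^2m}{|\mathcal I|^2}+\frac{|\mathcal I|}\delta\ge3\pi^{2/3}m^{1/3}.
\end{equation}

Now take a sequence of such functions, supported in a fixed interval, with $w_n'^2dt\rightharpoonup\omega$. Let $\zeta>0$ be continuous. We claim that if the left side of the next inequality is finite, then $\omega$ is purely atomic and
\begin{equation}\label{oned}
\liminf\int\zeta\bigl(\delta_n^2w_n''^2+\delta_n^{-1}1_{\{w_n>0\}}\bigr)dt\ge3\pi^{2/3}\sum_t\zeta(t)\,\omega(\{t\})^{1/3}.
\end{equation}
Pass to a subsequence attaining the lower limit, and order the components by decreasing mass $m_{n,j}$. Their lengths are at most $C\delta_n\to0$, and \eqref{wirt} gives $m_{n,j}\le Cj^{-3}$. We may assume that the $j$th component shrinks to a point $t_j$ and that $m_{n,j}\to m_j$. Then $\omega$ is the sum of the point masses $m_j$ at $t_j$. Now \eqref{oned} follows from \eqref{wirt}, Fatou's lemma, and subadditivity of the cube root.

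\medskip\noindent{\bf Step 3:} \emph{Slicing.} Fix a unit vector $\xi$. Along a subsequence, on almost every line parallel to $\xi$, we have $v_n\cdot\xi\to v\cdot\xi$ and the strain tends to zero, both in $L^1$. On such a line $(\partial_\xi w_n)^2dt$ converges to the slice of $\mu\xi\cdot\xi$. By Fatou's lemma and Step~2, almost every slice is purely atomic.

For a $BV$ function, the atoms of the derivatives of the slices are exactly the slices of the jump part \cite[Theorem~3.108]{AFP}. Hence
\[
\mu\xi\cdot\xi=([v]\cdot\xi)(\nu\cdot\xi)\,\Hm\llcorner J\qquad\text{for every }\xi,
\]
where $[v]$ is the jump. Since $\mu\ge0$, this forces $[v]=\theta\nu$ with $\theta\ge0$. Thus $v\in\N$.

\medskip\noindent{\bf Step 4:} \emph{The energy.} Let $\mathcal E$ be a weak limit of the measures $(\delta_n^2|\nabla^2w_n|^2+\delta_n^{-1}1_{\{w_n>0\}})dx$, taken along a subsequence attaining the lower limit in (ii). Integrate \eqref{oned} over the lines parallel to $\xi$, and use Fatou's lemma and the coarea formula. Since $\zeta$ is arbitrary,
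\[
\mathcal E\ge3\pi^{2/3}\,\theta^{1/3}|\nu\cdot\xi|^{4/3}\,\Hm\llcorner J .
\]
Take the pointwise supremum of these densities over a countable dense set of directions. This gives $\mathcal E(\R^2)\ge3\pi^{2/3}F(v)$ and proves (ii). \qed

\begin{proof}[Proof of the Corollary]
Lemma~\ref{cascade} with $U=\Omega$ shows that $\inf F<\infty$. Theorem~\ref{thm-main} then gives attainment of the minimum, formula \eqref{main}, and the statement about limit points. Every $v\in\N$ has $\int_J\theta\,d\Hm=2|\Omega|$, so $F_\Omega>0$.

Let $S,B,D$ be subsequential limits of the membrane, bending, and debonding energies divided by $\kappa_n$. Their sum is $3\pi^{2/3}F_\Omega$. Steps 2--4 remain valid with $\lambda\delta_n$ in place of $\delta_n$. So $\lambda^2B+\lambda^{-1}D\ge3\pi^{2/3}F_\Omega$ for every $\lambda>0$. It follows that $S=0$ and that the left side is minimal at $\lambda=1$, which gives $D=2B$.
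\end{proof}

\section{Discussion}\label{sec-disc}

We have replaced a nonconvex free boundary problem by a problem about weighted networks, with no loss at leading order. The two exponents bounding the range \eqref{regime} cannot be improved. If $\kappa\to\infty$, then \eqref{main} fails because the flat film has energy $2|\Omega|$. If $\kappa\ll\sigma\ll1$, it fails on a rectangle because of the lower bound $c\sigma$ of \cite{BCDM,BCM}.

The two borderline regimes are not covered. When $\kappa\sim1$ we expect the cells to retain elastic strain. When $\kappa\sim\sigma$ we expect an additional boundary energy. We have also not identified the $\Gamma$-limit for nonconvex domains, or for films with free edges.

It is natural to ask what the minimizers of $F$ look like. Theorem~\ref{thm-dens} shows that locally finite networks come arbitrarily close to the minimum. Are the minimizers themselves locally finite? Can $F_\Omega$ be computed for a square or a disc?

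Finally, our results concern global minimization in the von K\'arm\'an model. The blisters have large slopes in the rescaled variables, so the physical mismatch strain must be correspondingly small. Real blisters also grow irreversibly, and patterns selected by that history lie outside this analysis.

\appendix
\section*{Appendix}
\setcounter{section}{1}\setcounter{lemma}{0}\setcounter{equation}{0}

We prove the two facts used in Lemma~\ref{finite}.

\begin{lemma}\label{super}
Let $M\ge0$ be a compactly supported symmetric matrix measure with $\dd M=\beta-\alpha$, where $\alpha,\beta$ are compactly supported probability measures. Then there is a bounded continuous martingale with initial law $\alpha$ and final law $\beta$ that satisfies \eqref{occ}.
\end{lemma}

\begin{proof}
Let $M_\epsilon,\alpha_\epsilon,\beta_\epsilon$ be mollifications, compactly supported in a fixed disc $D=\{|x|<\rho\}$. Put $A_\epsilon=M_\epsilon+\epsilon I$. Let $X^\epsilon$ be the diffusion with generator $A_\epsilon:\nabla^2$ and initial density $\alpha_\epsilon$. Freeze it when it reaches $\partial D$, or earlier at the random rate $\beta_\epsilon(X^\epsilon)$. This is a bounded martingale.

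For smooth $\Phi$, let $u$ solve
\[
-A_\epsilon:\nabla^2u+\beta_\epsilon u=\Phi:A_\epsilon\quad\text{in }D,\qquad u=0\quad\text{on }\partial D .
\]
The maximum principle gives $|u|\le C\|\Phi\|_\infty(\rho^2-|x|^2)$, so the normal derivative $\partial_nu$ is bounded uniformly in $\epsilon$. By the Feynman--Kac formula, and then by integrating the equation over $D$,
\[
\frac12\Ex\int\Phi(X^\epsilon):d\langle X^\epsilon\rangle=\int_D\alpha_\epsilon u=\int_D\Phi:A_\epsilon+\epsilon\int_{\partial D}\partial_nu\ \longrightarrow\ \int\Phi:dM .
\]

Change time so that $\tr\langle X^\epsilon\rangle_t=\min\{t,T_\epsilon\}$. By the Burkholder--Davis--Gundy inequality, $\Ex T_\epsilon^2\le C$, and the pairs $(X^\epsilon,\langle X^\epsilon\rangle)$ are tight for locally uniform convergence. Let $(X,Q)$ be a limit in law. Then $X$ and $X\otimes X-Q$ are martingales, so $Q=\langle X\rangle$.

The functional $\int_0^t\Phi(X):dQ$ is bounded and continuous on paths for which $Q$ is uniformly Lipschitz. The times after $t$ contribute at most $C\,\Ex(T_\epsilon-t)_+\le C/t$. Hence \eqref{occ} holds for smooth $\Phi$, and so as an identity of measures. The initial law is $\alpha$. Taking $\Phi=\nabla^2\varphi$ and using It\^o's formula shows that the final law is $\beta$.
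\end{proof}

\begin{lemma}\label{sparse}
Let $x_i,y_j\in\R^2$ and $p_i,q_j\ge0$ be finite families. Suppose the system
\[
P_{ij}\ge0,\qquad\sum_jP_{ij}=p_i,\qquad\sum_jP_{ij}y_j=p_ix_i,\qquad\sum_iP_{ij}=q_j
\]
has a solution. Then it has one with $\sum P_{ij}^{1/3}\le3\sum p_i^{1/3}+\sum q_j^{1/3}$.
\end{lemma}

\begin{proof}
Take a vertex of the polytope of solutions. The columns of the constraint matrix that correspond to its positive entries are linearly independent. An entry larger than $s$ has $p_i>s$ and $q_j>s$. Its column involves only the three equations indexed by $i$ and the one indexed by $j$. Hence
\[
\#\{P_{ij}>s\}\le3\,\#\{p_i>s\}+\#\{q_j>s\}.
\]
Multiply by $\frac13s^{-2/3}$ and integrate over $s>0$.
\end{proof}

\end{document}
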